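# Throughput optimality of a greedy randomized algorithm in a queueing system with general packing constraints and arbitrary job sizes

Claude

*Autonomous unpublished manuscript*

## Abstract

We study a queueing model of a computing cluster. Jobs wait for one of finitely many servers. A server can run several jobs at once, subject to packing constraints, and a started job cannot be interrupted or moved. Job sizes have an unknown distribution, which may be continuous and multi-dimensional. Service times are general and may depend on the sizes.

The best known guarantee for an algorithm that does not know the size distribution is $2/3$ of the maximum throughput, with a single resource. We show that the full throughput is reached, with any number of resources, by a mirror image of the Greedy-Random (GRAND) algorithm of Stolyar and Zhong. Each server, at a rate growing slowly with the queue length, picks a waiting job uniformly at random and starts it if it fits. The system is then stable whenever some schedule, even a preemptive and clairvoyant one, can carry a slightly larger load.

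For finitely many queues we also show that no global information is needed: each queue may set its rates from its own length alone. This proves a conjecture of Rajagopalan, Shah and Shin on random access networks.

## 1 Introduction

The problem in this paper comes from scheduling jobs in a shared computing cluster. A job asks for amounts of several resources, such as processors and memory, and holds them on one server until it completes. The classical throughput-optimal algorithms keep one queue for each job type, so they need a finite list of types. In real clusters the requirements take so many values that a continuous distribution is the natural model [4, 5].

Call an algorithm *oblivious* if it uses no knowledge of the arrival rate or of the distributions of sizes and service times. For a single resource, Psychas and Ghaderi [4] gave oblivious algorithms that guarantee $1/2$ and $2/3$ of the maximum throughput. Recently Yao, Kowalik and Grosof [5] constructed throughput-optimal *families* of policies by discretizing the requirements. The member of the family has to be chosen to suit the traffic. This leaves the following question: *is there one oblivious, non-preemptive algorithm that reaches the maximum throughput for every size distribution?*

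We show that there is, using the idea behind GRAND [1]. That algorithm works in an infinite-server system with no queue. A customer picks uniformly among the occupied servers where it fits and $aZ$ designated empty servers, where $Z$ is the number of customers. Departures undo poor placements. The flows of arrivals and departures balance along each edge between configurations, which yields a product form. An entropy function then certifies that the packing is nearly optimal when $a$ is small.

We exchange the roles of customers and servers, and call the result GRAND-Q. With $Z$ now the number of waiting jobs, and $g$ a slowly growing function, it works as follows:

(a) each server makes attempts at rate $g(Z)$;

(b) in an attempt, the server picks a waiting job uniformly at random;

(c) the job starts if it fits, and otherwise keeps waiting.

The quantity $Z/g(Z)$ takes the place of $aZ$. The algorithm estimates nothing and solves no packing problem. It does not even see the sizes, only the outcomes of the fit tests.

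The reason it works is that a uniform choice does not depend on how jobs are grouped into types. Any group is tried at a rate proportional to its size. Hence the entropy argument applies to *every* finite partition of the sizes at once. The partition can be chosen in the proof, with full knowledge of the traffic, and the algorithm never needs it.

GRAND-Q uses one global quantity, $Z$. Our second result removes global information altogether when there are finitely many queues. Its proof again compares the two opposite flows along each edge with a product form.

### 1.1 Brief review of previous work

GRAND was extended in [2, 3], for models without queues and with finitely many types. For queueing models with finitely many types, non-preemptive versions of MaxWeight were studied in [6, 7].

The closest algorithm to ours is that of Ghaderi [8]. It has a Poisson clock for each type and is analyzed by comparison with a loss system. That approach comes from adaptive random access (CSMA) [9, 10, 11]. We borrow two of its standard steps: freezing the queue for a short time, and bounding a product-form mean through the partition function. With constant $g$, steps (a)–(c) are a constant retrial rate discipline, as in [18].

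Our model is in continuous time with Poisson arrivals, as in [5], whereas [4] uses time slots.

For random access, Rajagopalan, Shah and Shin [10] and Shah and Shin [11] proved throughput optimality with weights $\log\log$ of the queue lengths. Faster-growing weights were allowed in [12]. These proofs raise every weight to a floor that depends on the largest queue in the network. It was conjectured in [10] that the floor is unnecessary, and to our knowledge this has remained open. Shah, Shin and Tetali [13] avoided message passing with a different algorithm, in which nodes learn their neighbors' weights. Some growth restriction is needed, since aggressive rates can cause instability [14]. Our argument is related to entrywise perturbation bounds for Markov chains [17].

### 1.2 Layout of the rest of the paper

Section 2 contains the models and the main results. Section 3 reduces the capacity condition to a finite linear one. Section 4 analyzes GRAND-Q, and Section 5 treats the local algorithm. Open questions are collected in Section 6.

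### 1.3 Basic notation and conventions

Vectors are written in bold, and $\|Y\|_q=(\mathbb E|Y|^q)^{1/q}$. The letter $C$ denotes a finite positive constant that may change from line to line. It may depend on the model and on fixed exponents, but never on the state. Asymptotic notation is uniform over all states with a given number of waiting jobs (in Section 5, with a given largest queue). We write $Y\le z^{o(1)}$ if $Y\le C_\epsilon(2+z)^\epsilon$ for every $\epsilon>0$.

## 2 Model and main results

Jobs have types in a standard Borel space $\mathcal V$. They arrive as a Poisson process with intensity $dt\,\lambda(dv)$, where $\Lambda=\lambda(\mathcal V)\in(0,\infty)$. Given its type $v$, a job has an independent positive service time with distribution $F_v$ and mean $m(v)$. The load measure is $\rho(dv)=m(v)\lambda(dv)$.

**Assumption 1.** We have $m_0=\inf_v m(v)>0$. There is a random variable $\bar S$ that stochastically dominates every $F_v$ and has $\mathbb E\bar S^p<\infty$ for some $p>1$. We write $\bar m=\mathbb E\bar S$.

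There are $N$ servers. For each server $s$, a measurable family of finite multisets of types is *feasible*. The family contains the empty set and is monotone: removing a job preserves feasibility. Every type fits alone into at least one server. We put no bound on the number of jobs in a server. Jobs in service do not slow each other down.

The main example is *vector packing*. Here $\mathcal V\subset\mathbb R_+^d$, and a multiset is feasible for $s$ if its sum is at most a capacity vector $\boldsymbol b^s$.

**Assumption 2.** There is a countable family $\mathcal C$ of measurable subsets of $\mathcal V$ with the following property. For all $s$ and $k$, $\lambda^{\otimes k}$-almost every $k$-tuple feasible for $s$ lies in a product $C_1\times\dots\times C_k$, with all $C_i\in\mathcal C$, that contains only tuples feasible for $s$.

This is trivial when $\mathcal V$ is countable. *For vector packing it holds for every $\lambda$* (Lemma 8).

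**Definition 3 (capacity).** A number $\phi>0$ is *supportable* if, with arrival measure $\phi\lambda$ and an empty initial state, some measurable schedule satisfies
$$\liminf_{t\to\infty}t^{-1}\,\mathbb E[\text{unfinished work at time }t]=0 .$$
The schedule may preempt and migrate jobs at no cost, and may know all future arrivals and service times. Let $\phi^*$ be the supremum of the supportable numbers.

If $\phi^*<1$, the expected unfinished work grows linearly under every algorithm.

**Definition 4 (GRAND-Q).** Fix a continuously differentiable $g:\mathbb R_+\to[1,\infty)$ such that
$$0\le xg'(x)\le g(x),\qquad g(x)\to\infty,\qquad g(x)=o(\log x).$$
One example is $g(x)=\sqrt{\log(e+x)}$. While $Z(t)\ge1$ jobs are waiting, each server makes attempts at rate $g(Z(t))$. In an attempt it picks a waiting job uniformly at random. If the job fits, it starts and runs to completion.

Put $U(x)=x/g(x)$. Each pair of a waiting job and a server is then tried at rate $1/U(Z(t))$. Since $U$ and $g$ are both nondecreasing,
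$$U(x')/U(x)\ \text{ lies between }1\text{ and }x'/x,\qquad x,x'>0. \tag{1}$$

Our first main result says that GRAND-Q loses no throughput.

**Theorem 5.** *Let Assumptions 1 and 2 hold, and let $\phi^*>1$. Under GRAND-Q, the time between successive instants at which the system becomes empty has finite mean. The system, started empty, converges to a stationary regime, in which $\mathbb E Z(\infty)^q<\infty$ for all $0<q<p-1$.*

In particular, the mean queue length is finite if $p>2$.

The proof uses a finite description of capacity. Let $\{\mathcal V_j\}$ be a finite measurable partition of $\mathcal V$ into *cells*, and put $\rho_j=\rho(\mathcal V_j)$. A *pattern* is an array $\boldsymbol k=(k_{js})$ of nonnegative integers such that, for each $s$, *every* multiset with $k_{js}$ types from each cell $j$ is feasible for $s$. Write $k_j=\sum_s k_{js}$.

**Theorem 6.** *Under the hypotheses of Theorem 5, there are $\delta>0$, a finite partition, and a random pattern $\boldsymbol k$ with finitely many values, such that $\mathbb Ek_j\ge(1+\delta)\rho_j$ for all $j$.*

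For the second main result we use the random access model of [10, 11]. There are $n$ queues. The set of active queues $\boldsymbol\sigma(t)$ belongs to a monotone family $\mathcal K\subset\{0,1\}^n$ that contains the unit vectors $\boldsymbol e_i$. At each positive integer time, queue $i$ independently receives a unit of work with probability $\lambda_i$. Its workload $Q_i$ drains at unit rate while it is active and nonempty.

During $[t,t+1)$, for integer $t$, an inactive queue $i$ activates at rate $\alpha(Q_i(t))$, provided that $\boldsymbol\sigma+\boldsymbol e_i\in\mathcal K$. An active queue deactivates at rate $\beta(Q_i(t))$. We require that, for some constant $C_0$:

- $f=\log(\alpha/\beta)$ is nonnegative and nondecreasing, with $f(q)\to\infty$ and $f(q)=o(\log q)$;
- $|\log\alpha|$ and $|\log\beta|$ are at most $f+C_0$;
- $\log\alpha$ and $\log\beta$ vary by at most $C_0$ on each interval $[q,3q]$, $q\ge1$.

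**Theorem 7.** *If $(1+\delta)\boldsymbol\lambda$ is in the convex hull of $\mathcal K$ for some $\delta>0$, then the chain $(\boldsymbol Q(t),\boldsymbol\sigma(t))$, $t=0,1,\dots$, is positive Harris recurrent.*

**Remark 1.** The conjecture of [10] is the case where $\mathcal K$ consists of the independent sets of a graph, and
$$f(q)=\log\log(e+q),\qquad \alpha=\frac{e^f}{1+e^f},\qquad \beta=\frac1{1+e^f}.$$
The choice $\alpha=e^f$, $\beta=1$ is the local counterpart of GRAND-Q.

## 3 Proof of Theorem 6

No algorithm appears in this section. We begin with the claim about vector packing.

**Lemma 8.** *Vector packing satisfies Assumption 2 for every $\lambda$.*

*Proof.* Let $D$ be the countable set consisting of the rationals and the atoms of the $d$ marginals of $\lambda$. Let $\mathcal C$ consist of the sets $\{v\in\mathcal V: v\le\boldsymbol a\}$ with $\boldsymbol a\in D^d$.

Fix $s$, $k$ and a resource. Consider the $k$-tuples that use up this resource exactly, with some job whose requirement for it is outside $D$. By Fubini's theorem, they form a null set. Take a feasible tuple outside these $d$ null sets. For each resource, either all its requirements are in $D$, or there is slack and we can round them up to rationals. This gives $\boldsymbol a_i\in D^d$ with $v_i\le\boldsymbol a_i$ and $\sum_i\boldsymbol a_i\le\boldsymbol b^s$. $\Box$

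*Proof of Theorem 6.* Take a supportable $\phi>1$, and $\eta>0$ with $1+2\eta<\phi$. Choose a schedule and a time $t$ at which the expected unfinished work is at most $\eta t$. Let $K$ be the placement of the running jobs at an independent uniform time in $[0,t]$. Let $K(A)$ count those with types in $A$. Comparing the work that has arrived with the work done gives
$$\mathbb EK(A)=\phi\rho(A)-R(A), \tag{2}$$
where $R$ is a nonnegative measure of total mass at most $\eta$.

Let $\mathcal P_l$ be the partition generated by the first $l$ members of $\mathcal C$ and by the $N$ sets $\{v:v\text{ fits alone into }s\}$. Let $B_l$ be the event that $K(\mathcal V)\le l$ and the cell counts of $K$ form a pattern of $\mathcal P_l$.

The types of the arriving jobs are i.i.d. So, with probability 1, every feasible tuple of distinct jobs lies in a product as in Assumption 2. Hence $B_l$ occurs for all large $l$, whatever the schedule. Since $\mathbb EK(\mathcal V)<\infty$, we can fix $l$ with $\mathbb E[K(\mathcal V);B_l^c]\le\eta$.

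Let $\boldsymbol k'$ be the array of cell counts of $K$ on $B_l$, and the zero pattern otherwise. By (2),
$$\mathbb Ek'_j\ge\phi\rho_j-\epsilon_j,\qquad \epsilon_j\ge0,\qquad \sum_j\epsilon_j\le2\eta .$$
For each cell $j$ there is a pattern consisting of one job from that cell. Give it weight $\epsilon_j$, give the law of $\boldsymbol k'$ weight 1, and normalize. The resulting random pattern has $\mathbb Ek_j\ge\phi\rho_j/(1+2\eta)$. $\Box$

## 4 Busy cycles under GRAND-Q. Proof of Theorem 5

Fix the partition from Theorem 6 and delete its $\lambda$-null cells. Let $J$ be the number of remaining cells. Then $\rho_{\min}=\min_j\rho_j>0$.

A *cycle* starts with no job in service. It ends at the next departure that leaves all servers empty. The algorithm never sees a waiting job's service time, so we may draw that time when the job starts. The multisets of waiting types at the ends of cycles therefore form a Markov chain.

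Consider a cycle that starts with the queue $Q=\{v_1,\dots,v_z\}$. Let $L$ be its length, and let $X$ be the number of arrivals and starts in it. Put
$$W_j=\sum_{\ell:\,v_\ell\in\mathcal V_j}m(v_\ell),\qquad W=\sum_jW_j,$$
so that $m_0z\le W\le\bar mz$. For $z\ge1$, put
$$x_j=W_j/U(W),\qquad w_j=\log(1+x_j).$$
Note that $\sum_jx_j=g(W)$.

Our Lyapunov function is an entropy, in which $U(W)$ has the role that the number of designated empty servers has in [1]:
$$V(\boldsymbol W)=U(W)\sum_j\big[(1+x_j)\log(1+x_j)-x_j\big],\qquad V(\boldsymbol 0)=0 .$$
Differentiating gives
$$\frac{\partial V}{\partial W_j}=w_j-U'(W)\sum_i\big[x_i-\log(1+x_i)\big].$$
Since $0\le U'\le1/g$, it follows that
$$w_j-1\le\partial V/\partial W_j\le w_j . \tag{3}$$
The function $V$ is nonnegative, and it is bounded when $z$ is bounded. Since $\max_jx_j\ge g(W)/J\to\infty$, we have $V\ge z$ for large $z$.

For $z\ge1$ we compare the cycle with that of a *frozen system*. There, each pair $(\ell,s)$ with $\ell\le z$ is tried at the constant rate $1/U(z)$. A successful attempt starts a fresh copy of job $\ell$, and the queue never changes. Let $L^\circ$ be the cycle length of the frozen system. Let $X^\circ$ be the number of copies started, plus the number of real arrivals, in $[0,L^\circ]$.

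The frozen system is a loss system with finitely many Poisson classes and a monotone feasible set. For such systems, with arbitrary service time distributions of finite mean, the stationary law of the class counts is the product of Poisson laws truncated to the feasible set [15]. Here it is
$$G(\boldsymbol y)=\frac1\Xi\prod_{\ell,s}\frac{(m(v_\ell)/U(z))^{y_{\ell s}}}{y_{\ell s}!},\qquad\boldsymbol y\text{ feasible}, \tag{4}$$
where $y_{\ell s}$ counts the copies of job $\ell$ in server $s$, and $\Xi$ normalizes. Let $y_j$ be the total number of copies from cell $j$, and let $n_j=\mathbb E_Gy_j$.

The following lemma is the key step. Although $G$ is defined on individual jobs, the lemma involves only the totals over cells.

**Lemma 9.** *For every queue with $z\ge1$,*
$$\sum_j\big[(w_j+1)\rho_j-(w_j-2)n_j\big]\le C-\delta\rho_{\min}\log g(W).$$

*Proof.* Put $\theta_j=W_j/U(z)$. By (1), $x_j/C\le\theta_j\le Cx_j$.

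*Lower bound on $\Xi$.* Let $\boldsymbol k$ be a pattern. All arrays $\boldsymbol y$ with cell counts $\boldsymbol k$ are feasible. By the multinomial theorem, their total weight in (4), before normalization, is
$$\prod_{j,s}\theta_j^{k_{js}}/k_{js}! .$$
Apply this to a pattern from Theorem 6, after removing its jobs in the cells with $x_j<1$. Monotonicity allows the removal. In the removed cells $w_j\le\log2$, and in the others $\log\theta_j\ge w_j-C$. Hence $\log\Xi\ge\sum_jk_jw_j-C$. Averaging over the finitely many patterns gives
$$\log\Xi\ge(1+\delta)\sum_j\rho_jw_j-C. \tag{5}$$

*Upper bound on $\Xi$.* Dropping the feasibility constraint in the sum gives
$$\Xi\;\mathbb E_G\exp\Big(-\sum_j(w_j-2)y_j\Big)\le\exp\Big(N\sum_j\theta_je^{2-w_j}\Big)\le C,$$
because $\theta_je^{-w_j}\le Cx_j/(1+x_j)\le C$. By Jensen's inequality,
$$\sum_j(w_j-2)n_j\ge\log\Xi-C. \tag{6}$$

By (5) and (6), the sum in the lemma is at most $C-\delta\sum_j\rho_jw_j$. Finally, $\max_jw_j\ge\log(g(W)/J)$. $\Box$

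Next we show that a cycle is short compared with the queue.

**Lemma 10.** *For $1\le q<p$, both $\|L+X\|_q$ and $\|L^\circ+X^\circ\|_q$ are at most $z^{o(1)}$.*

*Proof.* First let $B$ be the busy period of an infinite-server queue with Poisson arrivals of rate $R\ge1$ and service times distributed as $\bar S$. We claim that
$$\|B\|_p\le e^{CR}. \tag{7}$$

Let the busy period begin at $T_0=0$, and let $T_1$ be the departure time of its first job. Let $T_{i+1}$ be the maximum of $T_i$ and the departure times of the jobs arriving in $(T_{i-1},T_i]$. With $Y_i=T_i-T_{i-1}$ we have $B=\sum_iY_i$.

The jobs arriving up to $T_{i-1}$ determine $T_i$, and later arrivals are independent of them. Conditionally on those jobs,
$$\mathbb P(Y_{i+1}=0)\ge e^{-R\bar m},\qquad \mathbb EY_{i+1}^p\le RY_i\,\mathbb E\bar S^p .$$
Therefore $\mathbb P(Y_i>0)\le(1-e^{-R\bar m})^{i-1}$. By Hölder's inequality,
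$$\|Y_{i+1}\|_p^p\le R\,\mathbb E\bar S^p\;\|Y_i\|_p\;\mathbb P(Y_i>0)^{1-1/p}.$$
Induction gives $\|Y_i\|_p\le CR^{1/(p-1)}$ for all $i$. Substituting this back,
$$\|Y_{i+1}\|_p\le CR^{1/(p-1)}\,(1-e^{-R\bar m})^{(i-1)(p-1)/p^2}.$$
Summing over $i$ proves (7).

Now fix $t\ge1$ and put $R=Ng(z+2\Lambda t)$. As long as at most $2\Lambda t$ jobs have arrived, we can generate the attempts by thinning a Poisson process of rate $R$. Give its points i.i.d. marks distributed as $\bar S$. Couple each service time to be at most the mark of the attempt that starts the job.

Under this coupling, the part of the cycle after the first start is at most a copy of $B$. The wait for the first start has an exponential tail, since starts occur at rate at least 1 when the servers are empty and the queue is not. By (7) and Poisson tail bounds,
$$\mathbb P\big(L+X>(1+2\Lambda+2R)t\big)\le Ce^{-t/C}+e^{CR}t^{-p}.$$
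Since $g=o(\log)$, for every $\epsilon>0$ this yields
$$\mathbb P\big(L+X>C_\epsilon(2+z)^\epsilon t^{1+\epsilon}\big)\le C_\epsilon(2+z)^\epsilon t^{\epsilon-p},\qquad t\ge1 .$$
Integrating, with $\epsilon$ small, proves the first bound. The same proof applies to the frozen system. $\Box$

Let $\Delta$ be the change of $V$ over the real cycle. By (3), $|\Delta|\le C_\epsilon X(2+z+X)^\epsilon$ for every $\epsilon>0$. Hence
$$\|\Delta\|_q\le z^{o(1)},\qquad 1\le q<p. \tag{8}$$

**Lemma 11.** *For all sufficiently large $z$, $\mathbb E\Delta\le-\mathbb EL$.*

*Proof.* Put $t_0=z^{1/4}$ and $h_0=2(\Lambda+Ng(z))t_0$. Couple the real and frozen systems so that each pair (job, server) has common attempts at the smaller of its two rates. Common starts use the same service time. Until the first unmatched attempt, the two systems have the same jobs in service.

Suppose there have been at most $h_0$ arrivals and starts so far. Then the real queue differs from $Q$ by at most $h_0$ jobs. By (1), unmatched attempts occur at total rate at most $Ch_0/U(z)$.

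Let $\mathcal E$ be the event that:

- $L^\circ\le t_0$;
- there are at most $h_0$ arrivals and frozen attempts in $[0,t_0]$;
- there is no unmatched attempt in $[0,t_0]$.

By Lemma 10 and Poisson tail bounds, for large $z$,
$$\mathbb P(\mathcal E^c)\le\frac{\mathbb EL^\circ}{t_0}+Ce^{-t_0/C}+\frac{Ch_0t_0}{U(z)}\le z^{-1/5}. \tag{9}$$

Let $A_j$ be the sum of $m(v)$ over the cell-$j$ jobs arriving in $[0,L^\circ]$. Let $D_j$ be the same sum over the cell-$j$ copies started in that interval. On $\mathcal E$ we have $L=L^\circ$, and $W_j$ changes by $A_j-D_j$.

These changes are at most $\bar mh_0=o(U(W))$. Along the segment from $\boldsymbol W$ to $\boldsymbol W+\boldsymbol A-\boldsymbol D$, each $\log(1+x_j)$ therefore changes by $o(1)$. By (3), on this segment $\partial V/\partial W_j\in[w_j-2,w_j+1]$. So, on $\mathcal E$,
$$\Delta\le\Delta^\circ:=\sum_j\big[(w_j+1)A_j-(w_j-2)D_j\big].$$

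For a fixed $q\in(1,p)$, the variables $\Delta$, $\Delta^\circ$ and $L$ have $q$-norms at most $z^{o(1)}$. Hölder's inequality and (9) give
$$\mathbb E\Delta\le\mathbb E\Delta^\circ+o(1),\qquad\mathbb EL\le\mathbb EL^\circ+o(1). \tag{10}$$

By Wald's identity, $\mathbb EA_j=\rho_j\mathbb EL^\circ$. Also, $\mathbb ED_j$ is the expected total service time of the cell-$j$ copies in one cycle. By the renewal-reward theorem it equals $n_j\mathbb EL^\circ$. Lemma 9 now gives $\mathbb E\Delta^\circ\le-2\mathbb EL^\circ$ for large $z$. Since $\mathbb EL^\circ\ge m_0$, the lemma follows from (10). $\Box$

*Proof of Theorem 5.* Fix $r\in(1,p)$ and put $\kappa=\min(1,r-1)$. Taylor's formula gives
$$(V+\Delta)^r-V^r\le rV^{r-1}\Delta+C\big(V^{r-1-\kappa}|\Delta|^{1+\kappa}+|\Delta|^r\big).$$
By (8) and $V\ge z$, the last term has expectation $o(V^{r-1})$. By Lemma 11 and $\mathbb EL\ge m_0$, for large $z$,
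$$\mathbb E(V+\Delta)^r-V^r\le-z^{r-1}\mathbb EL .$$

Define the cost of a cycle by
$$H(Q)=\mathbb E\int_0^L(1+Z(t))^{r-1}dt\ \ge m_0 .$$
Since $Z(t)\le z+X$, Lemma 10 gives $H(Q)\le Cz^{r-1}\mathbb EL$ for $z\ge1$. For bounded $z$, both $H$ and $\mathbb E(V+\Delta)^r$ are bounded. Hence there is $z_0$ such that, for all $Q$,
$$\mathbb E(V+\Delta)^r-V^r\le-H(Q)/C+C\,I\{z<z_0\}. \tag{11}$$

Suppose $z<z_0$. Without arrivals, the system would empty within $z_0$ cycles, in expected time at most $z_0(1+\bar m)$. By Jensen's inequality, with probability at least $e^{-\Lambda z_0(1+\bar m)}$ no job arrives before this happens. So the number of visits of the chain to $\{z<z_0\}$ before it hits the empty queue has finite mean.

Sum (11) over the cycles between two visits to the empty queue (the comparison theorem, [16, Chapter 14]). We find that the expected integral of $(1+Z(t))^{r-1}$ over this period is finite.

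These visits are regeneration times of the whole system. The regeneration period has finite mean and begins with an exponential idle time. The system therefore converges to a stationary regime. By the renewal-reward theorem, $\mathbb EZ(\infty)^{r-1}<\infty$. $\Box$

## 5 Local rates. Proof of Theorem 7

Here freezing the queues is not enough, because short queues change their rates before the schedule has time to mix. We show instead that those rates vary over too small a range to matter.

Fix an initial state. Let $w_i=f(Q_i(0))$ and $F=\max_iw_i$, and let the largest queue tend to infinity, so that $F\to\infty$. Put
$$T=\lceil e^{(n+2)F}\rceil,\qquad \log M=2f(3T)+2C_0 .$$
Since $f(q)=o(\log q)$, we have $\log M=o(F)$.

During $[0,T]$ each queue changes by at most $T$. There are two cases:

- If $Q_i(0)\ge2T$, then $Q_i(t)$ stays in $[Q_i(0)/2,\,3Q_i(0)/2]$.
- Otherwise $Q_i(t)\le3T$ throughout.

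In both cases, *the rates of queue $i$ stay within a factor $M$ of their initial values $\alpha_i,\beta_i$.*

The initial rates have the product form $\pi(\boldsymbol\sigma)=e^{\boldsymbol w\cdot\boldsymbol\sigma}/\Xi$ on $\mathcal K$. On the edge joining $\boldsymbol\sigma$ and $\boldsymbol\sigma+\boldsymbol e_i$, the two opposite flows under $\pi$ are equal:
$$c=\pi(\boldsymbol\sigma)\alpha_i=\pi(\boldsymbol\sigma+\boldsymbol e_i)\beta_i\ \ge\ c_{\min}:=2^{-n}e^{-(n+1)F-C_0}.$$
By monotonicity, these edges make $\mathcal K$ connected.

Let $P(\boldsymbol\sigma)$ be the expected fraction of $[0,T]$ that the actual process spends in $\boldsymbol\sigma$, and put $u=P/\pi$.

**Lemma 12.** *For large $F$, $\max u\le(2M^2)^{|\mathcal K|}$.*

*Proof.* Consider an edge with flow $c$ and an endpoint $\boldsymbol\sigma$. The expected number of jumps from $\boldsymbol\sigma$ along this edge, divided by $T$, lies between $M^{-1}c\,u(\boldsymbol\sigma)$ and $Mc\,u(\boldsymbol\sigma)$. This holds however the rates depend on the past.

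Order the states so that $u_1\ge u_2\ge\cdots$. For $l<|\mathcal K|$, let $c_l\ge c_{\min}$ be the sum of $c$ over the edges that leave the set of the first $l$ states. On every path, exits from this set outnumber entrances by at most one. Therefore
$$M^{-1}c_lu_l\le Mc_lu_{l+1}+1/T .$$
For large $F$ we have $M/(Tc_{\min})\le1$, so $u_l\le M^2u_{l+1}+1$. The smallest value of $u$ is at most 1, because $\sum\pi u=1$. Iterating proves the lemma. $\Box$

*Proof of Theorem 7.* By Lemma 12, the relative entropy $\sum P\log u$ is at most $o(F)$. Expanding it gives
$$\sum_{\boldsymbol\sigma}P(\boldsymbol\sigma)\,\boldsymbol w\cdot\boldsymbol\sigma
=\log\Xi+\sum P\log P-\sum P\log u\ \ge\ w^*-o(F), \tag{12}$$
where $w^*=\max_{\boldsymbol\sigma\in\mathcal K}\boldsymbol w\cdot\boldsymbol\sigma\ge F$.

Let $V=\sum_i\int_0^{Q_i}f(q)\,dq$. Let $A_i$ be the number of arrivals to queue $i$ in $(0,T]$, and let $S_i$ be its active time. The $i$-th term of $V$ changes by at most
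$$w_i(A_i-S_i)+T\log M .$$
Indeed, if $Q_i(0)\ge2T$, the queue never empties and $f$ varies by at most $2C_0$. Otherwise, both the change and $w_i(A_i-S_i)$ are at most $Tf(3T)$ in absolute value.

The load condition gives $\boldsymbol w\cdot\boldsymbol\lambda\le w^*/(1+\delta)$. With (12),
$$\mathbb EV(T)-V(0)\le T\Big(-\frac{\delta}{1+\delta}F+o(F)\Big)\le-T,$$
whenever the largest queue exceeds some $z_0$. Applying this repeatedly, the expected time to reach the set $\{\max_iQ_i\le z_0\}$ is at most $V(0)$.

From this set, the state $(\boldsymbol0,\boldsymbol0)$ is reached within a bounded time with probability bounded away from zero. It suffices that there be no arrivals, and that the queues be active one at a time until they are drained. Over a bounded time $V$ grows by a bounded amount. By repeated trials, the expected time to reach $(\boldsymbol0,\boldsymbol0)$ is finite from every state, including $(\boldsymbol0,\boldsymbol0)$ itself. This proves positive Harris recurrence. $\Box$

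## 6 Discussion and further work

We have shown that uniform random selection, at a slowly growing rate, reaches the maximum throughput for every size distribution in vector packing, and under more general constraints. We have also shown that, with finitely many queues, each rate may depend on its own queue alone.

Both results are qualitative. The queue lengths at which our drift estimates take effect grow very quickly as the load approaches capacity, so the proofs give no useful delay bounds. The critical case $\phi^*=1$ is not treated.

The moment of order $p>1$ enters through Lemma 10, to control long cycles. We expect that it is not needed for stability.

**Conjecture 13.** *The first assertion of Theorem 5 holds if the moment condition in Assumption 1 is weakened to $\mathbb E\bar S<\infty$.*

Another direction is to combine the two results. Suppose several dispatchers share the servers, and each runs GRAND-Q on its own queue of jobs with arbitrary sizes. The bound in Lemma 12 depends on the number of configurations, so it does not extend to this setting. We do not know whether such a system is always stable below capacity.
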